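# Exact groupoids: decomposition complexity and weak containment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer two questions about the strength of exactness. First, we construct a graph of bounded degree that has property A but not finite decomposition complexity. Its growth can be arbitrarily close to polynomial, and it gives a principal amenable étale groupoid without finite dynamical complexity. The same homological obstruction shows that Thompson's group $F$ does not have finite decomposition complexity. Second, we prove that a locally compact groupoid is amenable if and only if it is exact in the sense of Kirchberg and Wassermann and its full and reduced $C^*$-algebras coincide. Exactness of the reduced $C^*$-algebra is not enough.

## Introduction

Anantharaman-Delaroche [AD] compares the forms that exactness takes for groupoids and studies their consequences. We consider two questions in this programme.

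- **(A)** Is finite decomposition complexity one more equivalent form of exactness?
- **(B)** Is an exact locally compact groupoid amenable as soon as its full and reduced $C^*$-algebras coincide?

Question (A) comes from coarse geometry, and we answer it negatively for metric spaces and groupoids. Question (B) is the last of the four problems listed in the introduction of [AD], and we answer it positively.

A countable group is exact if and only if it has Yu's property A [HR, Oz]. A space of bounded geometry has property A if and only if its coarse groupoid is amenable [STY]. Guentner, Tessera and Yu introduced *finite decomposition complexity* (FDC), which says that a space can be reduced to bounded pieces by repeatedly cutting it in two. They verified it for linear groups and elementary amenable groups, and deduced the stable Borel conjecture from it [GTY1, GTY2]. Dranishnikov and Zarichnyi defined a weaker *straight* version (sFDC), which also follows from asymptotic property C [DZ]. In bounded geometry,
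$$\text{finite asymptotic dimension}\ \Rightarrow\ \text{FDC}\ \Rightarrow\ \text{sFDC}\ \Rightarrow\ \text{property A}.$$
The analogue of FDC for étale groupoids is finite dynamical complexity, which implies amenability [GWY]. To our knowledge, the only known obstruction to FDC in bounded geometry was the failure of property A.

**Theorem A.** *Let $\omega:\mathbb N\to\mathbb R$ tend to $+\infty$. There is a connected graph $X$ of bounded degree such that*

1. *for all large $r$, every ball of radius $r$ has at most $r^{\omega(r)}$ vertices;*
2. *$X$ does not have sFDC, and hence has neither FDC nor asymptotic property C.*

*For $\omega=\log$, the graph $X$ has property A. It is an orbit of a second countable, principal, amenable, ample groupoid with compact unit space that does not have finite dynamical complexity.*

The growth condition is sharp, since polynomial growth implies finite asymptotic dimension [Pa]. Our obstruction also applies to groups.

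**Theorem B.** *A group of type $FP_\infty$ over a field that contains $\mathbb Z^N$ for every $N$ does not have sFDC. In particular, Thompson's group $F$ does not have FDC.*

The model for this statement is Kropholler's theorem on hierarchically decomposable groups of type $FP_\infty$ [Kro]. The use of Rips complexes at successive scales is in the spirit of [RTY]. Our main observation is that the $i$-th cut needs to respect only the cells of dimension at most $2^i$. It therefore suffices to find Euclidean spaces of all dimensions whose $j$-dimensional cells have a size depending only on $j$. General position lets us arrange this with slow growth.

We turn to (B). A groupoid has the *weak containment property* (WCP) if its full and reduced $C^*$-algebras coincide. Willett showed that this does not imply amenability [Wi]. It does for actions of exact groups [Ma, BEW], for étale groupoids that are strongly amenable at infinity [Kr1], and for inner exact groupoids with $T_0$ orbit space (Bönicke, see [AD, §11]). The case of uniform Roe algebras is treated in [FLZ]. We write KW-exact for exact in the sense of Kirchberg and Wassermann.

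**Theorem C.** *For a second countable locally compact Hausdorff groupoid $\mathcal G$ with a Haar system, the following conditions are equivalent:*

1. *$\mathcal G$ is amenable;*
2. *$\mathcal G$ has the (WCP) and is strongly amenable at infinity;*
3. *$\mathcal G$ has the (WCP) and is amenable at infinity;*
4. *$\mathcal G$ has the (WCP) and is KW-exact;*
5. *$Y\rtimes\mathcal G$ has the (WCP) for every second countable $\mathcal G$-space $Y$ with proper moment map.*

*On the other hand, there is a non-amenable such groupoid for which $C^*(\mathcal G)=C^*_r(\mathcal G)$ is of type I.*

Our argument gives measurewise amenability, and a rec}ent theorem of Kranz [Kr2] converts this into topological amenability.

Part 1 proves Theorems A and B and uses no $C^*$-algebraic results. Part 2 proves Theorem C and can be read independently.

**Conventions.** Chains have coefficients in a fixed field. For a simplicial complex $K$, we write $V(K)$ for its vertex set, $d_K$ for the graph metric on $V(K)$, and $C_*(K)$ for its oriented chain complex. Countable groups carry proper left-invariant metrics. For groupoids we follow [AD]. In particular, moment maps need not be open.

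# Part 1

## 1. Preliminaries

### 1.1. Decompositions

A family $\mathcal X$ of metric spaces is *$r$-decomposable* over a family $\mathcal Y$ if every member of $\mathcal X$ is the union of two sets, each of which is a union of members of $\mathcal Y$ at mutual distances $>r$.

The families with FDC form the smallest class with two properties. It contains the uniformly bounded families. It contains $\mathcal X$ whenever, for every $r$, the family $\mathcal X$ is $r$-decomposable over a family in the class.

A space $X$ has sFDC if for every sequence $r_1<r_2<\cdots$ there are families $\{X\}=\mathcal Y_0,\mathcal Y_1,\dots,\mathcal Y_n$ such that $\mathcal Y_{i-1}$ is $r_i$-decomposable over $\mathcal Y_i$ and $\mathcal Y_n$ is uniformly bounded.

**Definition 1.1.** A *tower* for $(r_i)$ is a sequence of partitions $\{X\}=\mathcal P_0,\mathcal P_1,\dots,\mathcal P_n$ of $X$, each refining the previous one. For $i\ge1$, every piece of $\mathcal P_i$ has a colour $0$ or $1$, and its *parent* is the piece of $\mathcal P_{i-1}$ containing it. We require that distinct pieces of $\mathcal P_i$ with the same parent and the same colour are at distance $>r_i$.

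If $X$ has sFDC, then every increasing sequence admits a tower with $\mathcal P_n$ uniformly bounded. Indeed, at each step we intersect the given decompositions with the pieces already constructed, and remove the first of the two sets from the second.

### 1.2. Controlled complexes and flats

Fix a non-decreasing sequence $D=(D_j)_{j\ge0}$ of positive numbers.

**Definition 1.2.** A *complex of type $D$* over $X$ is an augmented chain complex $E$ of vector spaces with a basis in each degree. The basis elements are called *cells*, and the augmentation is $1$ on every $0$-cell. Each cell $e$ has a non-empty *shadow* $|e|\subset X$, such that

- $\operatorname{diam}|e|\le D_j$ if $e$ has degree $j$;
- $|f|\subset|e|$ if $f$ occurs in $\partial e$.

Let $T_N$ be the standard $\mathbb Z^N$-invariant triangulation of $\mathbb R^N$. It has vertex set $\mathbb Z^N$ and subdivides the unit cubes.

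**Definition 1.3.** An *$N$-flat of type $D$* in $X$ consists of a complex $E$ of type $D$, a coarse embedding $\alpha:\mathbb Z^N\to X$, and an augmentation-preserving chain map $\iota:C_*(T_N)\to E$. We require a constant $t$ such that, whenever $e$ occurs in $\iota(\sigma)$ and $v$ is a vertex of $\sigma$, the shadow $|e|$ lies in the ball of radius $t$ about $\alpha(v)$.

In what follows, $t$ and the distortion of $\alpha$ may depend on $N$, but $D$ may not.

## 2. An obstruction to finite decomposition complexity

### 2.1. The nerves of a tower

Given a tower, we define simplicial complexes $\mathcal N_i$ with vertex set $\mathcal P_i$. The complex $\mathcal N_0$ is a point. Let $q:\mathcal P_i\to\mathcal P_{i-1}$ be the parent map. A set $S\subset\mathcal P_i$ is a simplex of $\mathcal N_i$ if $q(S)$ is a simplex of $\mathcal N_{i-1}$ and $S$ contains at most one piece of each colour with a given parent. Thus $q$ is simplicial, and
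$$C_j(\mathcal N_i)=0\qquad\text{for } j\ge 2^i. \tag{2.1}$$

If $e$ is a cell of a complex of type $D$, let $\mathcal N_i[e]$ be the full subcomplex spanned by the pieces that meet $|e|$. If $f$ occurs in $\partial e$, then $\mathcal N_i[f]\subset\mathcal N_i[e]$.

**Lemma 2.1.** *Consider a tower for a sequence with $r_i\ge D_{2^i}$, and a complex $E$ of type $D$. For each $i\le n$ there is an augmentation-preserving chain map $\phi_i:E\to C_*(\mathcal N_i)$ such that $\phi_i(e)\in C_*(\mathcal N_i[e])$ for every cell $e$.*

*Proof.* Let $\phi_0$ be the augmentation, and suppose that $\phi_{i-1}$ has been constructed.

Let $e$ be a cell of degree at most $2^i$, so that $\operatorname{diam}|e|\le r_i$. A piece of $\mathcal P_{i-1}$ meeting $|e|$ has at least one child meeting $|e|$, and at most one such child of each colour. Hence a set $S$ of vertices of $\mathcal N_i[e]$ is a simplex exactly when $q(S)$ is one.

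Choosing one such child for each vertex gives a simplicial section $s$ of $q:\mathcal N_i[e]\to\mathcal N_{i-1}[e]$, and $s\circ q$ is contiguous to the identity. Therefore
$$q_*:C_*(\mathcal N_i[e])\longrightarrow C_*(\mathcal N_{i-1}[e])$$
is surjective and is an isomorphism on homology. Its kernel is acyclic.

We define $\phi_i$ in degrees $j\le2^i$ by induction on $j$, so that $q_*\phi_i=\phi_{i-1}$. For a $j$-cell $e$, choose a lift $c\in C_j(\mathcal N_i[e])$ of $\phi_{i-1}(e)$. If $j=0$, put $\phi_i(e)=c$. Otherwise $\phi_i(\partial e)-\partial c$ is a cycle in the above kernel. It equals $\partial c'$ for some $c'$ in that kernel, and we put $\phi_i(e)=c+c'$.

In degrees $j>2^i$ put $\phi_i=0$. The identity $\partial\phi_i=\phi_i\partial$ holds in these degrees by (2.1). ∎

### 2.2. Flats of all dimensions

**Theorem 2.2.** *Suppose that, for one sequence $D$, the space $X$ has an $N$-flat of type $D$ for every $N\ge2$. Then $X$ does not have sFDC.*

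*Proof.* Put $r_i=D_{2^i}+i$. Suppose there is a tower for $(r_i)$ in which the pieces of $\mathcal P_n$ have diameter at most $b$. Since $X$ is unbounded, $n\ge1$. Take an $N$-flat $(E,\alpha,\iota,t)$ with $N=2^n$, and let $\phi_n$ be given by Lemma 2.1.

For each $P\in\mathcal P_n$, choose $u(P)\in\mathbb Z^N$ with $d(\alpha(u(P)),P)\le t$ if there is such a point, and put $u(P)=0$ otherwise. Order $\mathcal P_n$ and extend $u$ affinely. This gives a chain map $u_*$ from $C_*(\mathcal N_n)$ to the singular chains of $\mathbb R^N$. Set
$$\Psi=u_*\phi_n\iota .$$

If $P$ is a vertex of a simplex occurring in $\phi_n\iota(\sigma)$, and $v$ is a vertex of $\sigma$, then $d(\alpha(u(P)),\alpha(v))\le2t+b$. As $\alpha$ is a coarse embedding, there is $t'$ such that $\Psi(\sigma)$ is supported in the $t'$-neighbourhood $U_\sigma$ of $\sigma$, for every $\sigma$.

The sets $U_\sigma$ are convex and increase with $\sigma$. They also carry the standard inclusion $\Psi_0$ of simplicial chains into singular chains. The acyclic carrier theorem gives a chain homotopy $h$ with $\Psi_0-\Psi=\partial h+h\partial$ and $h(\sigma)$ supported in $U_\sigma$.

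Let $Q$ be the fundamental chain of $[-L,L]^N$, where $L>t'$ is an integer. By (2.1) we have $\Psi(Q)=0$, and so $\Psi(\partial Q)=0$. Hence
$$\Psi_0(\partial Q)=\partial h(\partial Q),$$
where $h(\partial Q)$ is supported in $\mathbb R^N\setminus\{0\}$. This is impossible, because $\partial Q$ generates $H_{N-1}(\mathbb R^N\setminus\{0\})$. ∎

### 2.3. Proof of Theorem B

Let $\Gamma$ be of type $FP_\infty$ over the coefficient field $k$. Choose a resolution $E$ of $k$ by finitely generated free $k\Gamma$-modules, with $E_0=k\Gamma$. The cells are the translates of the free generators.

Put $|g|=\{g\}$ in degree $0$. For a free generator $e$ of higher degree, let $|e|$ be the union of $\{1\}$ and the shadows of the cells in $\partial e$, and put $|ge|=g|e|$. There are finitely many orbits of cells in each degree, so $E$ has some type $D$.

If $\mathbb Z^N\le\Gamma$, the inclusion is a coarse embedding. The complex $C_*(T_N)$ is a finite free $k\mathbb Z^N$-resolution of $k$, so there is an equivariant augmentation-preserving chain map $C_*(T_N)\to E$. Equivariance provides the constant $t$, and Theorem 2.2 applies.

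Thompson's group $F$ is of type $FP_\infty$ [BG] and contains every $\mathbb Z^N$. ∎

## 3. Amenability without finite decomposition complexity

### 3.1. Thinning a skeleton

The next lemma replaces the $j$-skeleton of a complex by a complex whose local growth depends only on $j$. It rests on the general position argument of the Menger–Nöbeling embedding theorem.

**Lemma 3.1.** *For integers $j,\Delta\ge1$ there is a constant $a=a(j,\Delta)\ge1$ with the following property. Let $R\ge1$, and let $K$ be a connected simplicial complex with vertex degrees at most $\Delta$. Then there are*

- *a connected simplicial complex $K'$ with $V(K)\subset V(K')$,*
- *a map $p:V(K')\to V(K)$ that is the identity on $V(K)$,*
- *an augmentation-preserving chain map $\theta:C_*(K^{(j)})\to C_*(K')$,*

*such that:*

1. *balls of radius $r\in[1,R]$ in $K'$ have at most $(7r)^{2j}$ vertices;*
2. *the fibres of $p$ have at most $(aR)^{2j}$ elements;*
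3. *$d_K(px,py)\le d_{K'}(x,y)\le aR\,(d_K(px,py)+2)$;*
4. *if $\tau$ occurs in $\theta(\sigma)$, then $p(\tau)\subset\sigma$.*

*Proof.* Colour $V(K)$ with $m=\Delta^2+1$ colours so that distinct vertices at distance at most $2$ have different colours. Choose $w_1,\dots,w_m$ in the unit ball of $\mathbb R^{2j}$ such that any $2j+1$ or fewer of them are affinely independent. By compactness, there is $c=c(j,\Delta)\in(0,1]$ such that
$$\Big|\sum_l t_lw_l\Big|\ge c\sum_l|t_l|$$
whenever $\sum t_l=0$ and at most $2j+1$ of the $t_l$ are non-zero.

View the polyhedron $P$ of $K^{(j)}$ as a set of probability vectors on $V(K)$. Let $\psi:P\to\mathbb R^{2j}$ be the affine map sending a vertex of colour $l$ to $w_l$. Put $\kappa=4(j+1)R/c$ and define a metric on $P$ by
$$\delta(x,y)=\kappa\max\big(|\psi x-\psi y|,\ c\|x-y\|_1\big).$$

If the supports of $x$ and $y$ meet, their union consists of at most $2j+1$ vertices, all of different colours. In that case
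$$\delta(x,y)=\kappa|\psi x-\psi y|. \tag{3.1}$$
If the supports are disjoint, then $\delta(x,y)\ge2\kappa c>6R$.

Let $V(K')$ be a maximal subset of $P$ that contains $V(K)$ and whose distinct points are at $\delta$-distance at least $1$. Every point of $P$ is at distance $<1$ from $V(K')$. The simplices of $K'$ are the finite subsets of $\delta$-diameter at most $3$.

Let $p(x)$ be a vertex at which the vector $x$ is largest, so that its value there is at least $1/(j+1)$. Since $3/(\kappa c)<1/(j+1)$,
$$\delta(x,y)\le3\quad\Longrightarrow\quad p(x)\in\operatorname{supp}y. \tag{3.2}$$
We verify the four assertions with $a=1+8(j+1)/c$, so that $2\kappa+1\le aR$. Recall that a $1$-separated subset of a ball of radius $\rho$ in $\mathbb R^{2j}$ has at most $(2\rho+1)^{2j}$ points.

(1) Two points in a ball of radius $r\le R$ in $K'$ are at $\delta$-distance at most $6R$. So (3.1) applies, and $\kappa\psi$ maps the ball isometrically into a Euclidean ball of radius $3r$. It has at most $(6r+1)^{2j}$ vertices.

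(2) The supports of the points of $p^{-1}(v)$ all contain $v$. By (3.1), $\kappa\psi$ maps this fibre isometrically into a Euclidean ball of radius $\kappa$.

(3) By (3.2), $p$ sends adjacent vertices to equal or adjacent vertices. This gives the first inequality.

Now let $x,y\in V(K')$ lie in a common simplex of $P$. The segment between them has $\delta$-length at most $2\kappa$. Divide it into $\lceil2\kappa\rceil$ equal steps, and replace each interior division point by a point of $V(K')$ at distance $<1$. This gives $d_{K'}(x,y)\le2\kappa+1$. Applying this to the pairs $(x,px)$ and to the edges of $K$ proves connectedness and the second inequality.

(4) Subdivide $P$ barycentrically until all simplices have $\delta$-diameter at most $1$. Send each vertex of the subdivision to a point of $V(K')$ at distance $<1$. This map is simplicial. Let $\theta$ be subdivision followed by the induced chain map. Every vertex occurring in $\theta(\sigma)$ is within $\delta$-distance $1$ of a point of $\sigma$, so (3.2) gives the assertion. ∎

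### 3.2. The graph

Put $a_j=a(j,7^{2j+2})$. Choose $R_1<R_2<\cdots$ such that
$$R_j\ge\max(7,a_j^{2j}),\qquad \omega(r)\ge(j+3)^2\quad\text{for } r>R_j. \tag{3.3}$$
These choices are made once, independently of the dimension $N$ below.

Fix $N\ge2$ and let $K_N=T_N$. Its balls of radius $r\ge1$ have at most $(7r)^{2N}$ vertices. For $j=N-1,\dots,1$, apply Lemma 3.1 to $K_{j+1}$ with parameters $j$, $\Delta=7^{2j+2}$ and $R_j$. The required degree bound holds at each step, by assertion (1) with $r=1$. We obtain complexes $K_j$ and maps
$$p_j:V(K_j)\to V(K_{j+1}),\qquad \theta_j:C_*(K_{j+1}^{(j)})\to C_*(K_j).$$

Let $X_N$ be the $1$-skeleton of $K_1$. Put $\pi_j=p_{j-1}\cdots p_1:V(X_N)\to V(K_j)$, with $\pi_1$ the identity.

**Lemma 3.2.** *There is a sequence $D$, independent of $N$, such that $X_N$ has an $N$-flat of type $D$.*

*Proof.* Put $E_0=C_0(K_1)$ and $E_j=C_j(K_j)$ for $1\le j\le N$. In degree $1$ use the boundary map of $K_1$. For $1\le j<N$, define the differential $E_{j+1}\to E_j$ as the composite
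$$C_{j+1}(K_{j+1})\xrightarrow{\ \partial\ }C_j(K_{j+1})\xrightarrow{\ \theta_j\ }C_j(K_j).$$
Since the $\theta_j$ are chain maps, $E$ is an augmented chain complex.

The shadow of a $0$-cell is that vertex. The shadow of a $j$-simplex $\sigma$ of $K_j$ is $\pi_j^{-1}(\sigma)$. By Lemma 3.1(4), shadows decrease on passing to boundary cells. By Lemma 3.1(3), the preimage under $\pi_j$ of any simplex has diameter bounded in terms of $a_1R_1,\dots,a_{j-1}R_{j-1}$ alone. This defines $D_j$ independently of $N$, and we may take the sequence non-decreasing.

Define $\iota:C_*(T_N)\to E$ by
$$\iota_j=\theta_j\theta_{j+1}\cdots\theta_{N-1}\quad(1\le j\le N),\qquad \iota_0=\theta_1\cdots\theta_{N-1},$$
where the empty product is the identity. This is an augmentation-preserving chain map.

Let $\alpha$ be the inclusion $\mathbb Z^N=V(K_N)\subset V(K_1)$. It is a quasi-isometry by Lemma 3.1(3). By Lemma 3.1(4), the shadows of the cells in $\iota(\sigma)$ lie in $\pi_N^{-1}(\sigma)$. This set contains $\alpha(v)$ for every vertex $v$ of $\sigma$, so we can take $t=D_N$. ∎

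Choose a vertex in each $X_N$, and join those of $X_N$ and $X_{N+1}$ by an edge. Call the resulting graph $X$. It is connected, has bounded degree, and contains every $X_N$ isometrically. Lemma 3.2 and Theorem 2.2 show that $X$ does not have sFDC.

To estimate its growth, let $R_{j-1}<r\le R_j$ with $j\ge2$, and put $m=\min(j,N)$. The map $\pi_m$ is $1$-Lipschitz, and by (3.3) the fibres of $p_i$ have at most $R_i^{2i+1}$ elements. A ball of radius $r$ in $X_N$ therefore has at most
$$(7r)^{2m}\prod_{i<m}R_i^{2i+1}\ \le\ r^{4m+m^2-1}\ \le\ r^{j^2+4j-1}$$
vertices.

A ball of radius $r$ in $X$ meets at most $2r+1\le r^2$ of the graphs $X_N$. Each intersection lies in a ball of radius $r$ of that graph. The ball thus has at most $r^{(j+2)^2}\le r^{\omega(r)}$ vertices. This proves assertions (1) and (2) of Theorem A.

### 3.3. The groupoid

Take $\omega=\log$. Then $X$ has uniformly subexponential growth, so it has property A [Tu]. We now give a second countable version of its coarse groupoid.

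Properly colour the edges of $X$ with finitely many colours. Each colour defines an involution of the vertex set. This gives a transitive action of a free product $\Gamma$ of finitely many copies of $\mathbb Z/2$. For each $m$, choose a finite vertex colouring $\chi_m$ that distinguishes vertices at distance at most $m$.

Let $Z$ be the spectrum of the smallest unital invariant $C^*$-subalgebra of $\ell^\infty(X)$ containing $c_0(X)$ and the characteristic functions of all vertex colour classes. The space $Z$ is compact, metrizable and totally disconnected, and it contains $X$ as a dense orbit.

If $g\in\Gamma$ has length at most $m$, its fixed point set in $Z$ is the clopen set $\{z:\chi_m(gz)=\chi_m(z)\}$. Hence the orbit relation $\mathcal G$, with the quotient topology from $\Gamma\times Z$, is a second countable, Hausdorff, principal, ample groupoid.

The word length $\ell$ on $\mathcal G$ is continuous and proper. The number of arrows of length at most $r$ in $\mathcal G^z$ is locally constant in $z$. By density, it satisfies the growth bound of $X$.

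For $\varepsilon>0$, let $m_\varepsilon^z$ be the probability measure on $\mathcal G^z$ proportional to $e^{-\varepsilon\ell}$. The normalizing series converges uniformly, so this system is continuous. Moreover,
$$\|\gamma m_\varepsilon^{s(\gamma)}-m_\varepsilon^{r(\gamma)}\|_1\le e^{2\varepsilon\ell(\gamma)}-1 .$$
Letting $\varepsilon\to0$ shows that $\mathcal G$ is amenable.

Finite dynamical complexity [GWY] means that $\mathcal G$ belongs to the smallest class of open subgroupoids with the following two properties. It contains the relatively compact ones. It contains $\mathcal H$ whenever, for each $r$, there is an open cover $\mathcal H^{(0)}=U_0\cup U_1$ such that, for each $i$, the arrows of $\mathcal H$ of length at most $r$ with source in $U_i$ generate a member of the class.

Associate with $\mathcal H$ the family of its orbits in $X$. A relatively compact subgroupoid gives a uniformly bounded family. Since $\mathcal G$ is principal, a cover as above gives an $r$-decomposition over subsets of the orbits of the two generated subgroupoids. Finite dynamical complexity of $\mathcal G$ would therefore imply FDC for $X$. This completes the proof of Theorem A. ∎

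# Part 2

## 4. Weak containment, exactness and amenability

Here $\mathcal G$ is a second countable locally compact Hausdorff groupoid with Haar system $\lambda$. The regular representation $\Lambda_x$ acts on $L^2(\mathcal G^x,\lambda^x)$, and $\Lambda_x(b)$ has kernel $b(\gamma_1^{-1}\gamma_2)$.

Recall that $\mathcal G$ is *KW-exact* if reduced crossed products by $\mathcal G$ preserve short exact sequences. It is *inner exact* if
$$0\to C_r^*(\mathcal G(U))\to C_r^*(\mathcal G)\to C_r^*(\mathcal G(\mathcal G^{(0)}\setminus U))\to0$$
is exact for every open invariant set $U$. The corresponding sequence of full algebras is always exact.

### 4.1. Measured amenability

Fix a quasi-invariant probability measure $\mu$ on $\mathcal G^{(0)}$. Put $\nu=\mu\circ\lambda$ and $\nu_0=(d\nu/d\nu^{-1})^{-1/2}\nu$.

Let $\mathscr B$ be the convolution $*$-algebra of bounded Borel functions on $\mathcal G$ with compact support. Its trivial representation $\pi_0$ acts on $L^2(\mu)$, and its regular representation $\pi_1$ acts on $\int^\oplus L^2(\mathcal G^x)\,d\mu(x)$. Both are given by
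$$\langle\xi,\pi_i(b)\eta\rangle=\int b(\gamma)\,\langle\xi(r(\gamma)),\gamma\cdot\eta(s(\gamma))\rangle\,d\nu_0(\gamma).$$
Their restrictions to $C_c(\mathcal G)$ extend to non-degenerate representations of $C^*(\mathcal G)$. Moreover, $\|\pi_1(b)\|$ is the $\mu$-essential supremum of $\|\Lambda_x(b)\|$. See [Re, Chapter II] and [ADR, §6.1].

The following criterion is essentially in [AD03]. We include a proof.

**Lemma 4.1.** *If $\|\pi_0(b)\|\le\|\pi_1(b)\|$ for every $b\in\mathscr B$, then $(\mathcal G,\lambda,\mu)$ is amenable.*

*Proof.* The map $\pi_1(b)\mapsto\pi_0(b)$ is a non-degenerate representation of the closure of $\pi_1(\mathscr B)$. Multiplication by $\varphi\in L^\infty(\mu)$ is a multiplier of this algebra, acting by $b\mapsto(\varphi\circ r)b$. The vector $1\in L^2(\mu)$ thus gives a state on $C^*(\pi_1(\mathscr B),L^\infty(\mu))$ with values $\int b\,d\nu_0$ and $\int\varphi\,d\mu$. This state is a weak-$*$ limit of vector states of finite multiples of $\pi_1$.

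Fix $f\in C_c(\mathcal G)_+$. As $\xi$ ranges over the unit vectors of these multiples, the pairs
$$\big(\|\xi(\cdot)\|^2,\ \langle\xi,\pi_1(f)\xi\rangle\big)\in L^1(\mu)\times\mathbb C$$
form a convex set. Its weak closure contains $(1,\int f\,d\nu_0)$, and so does its norm closure.

Normalize $\xi$ fibrewise to a field $\eta$ of unit vectors, making any measurable choice where $\xi$ vanishes. Then $\|\eta-\xi\|^2\le\int|1-\|\xi(x)\|^2|\,d\mu$. Consequently
$$\int f(\gamma)\|\eta(r(\gamma))-\gamma\cdot\eta(s(\gamma))\|^2d\nu_0=2\operatorname{Re}\Big(\int f\,d\nu_0-\langle\eta,\pi_1(f)\eta\rangle\Big)$$
can be made arbitrarily small.

The functions $\gamma\mapsto\|\eta(r(\gamma))(\gamma)\|^2$ are probability densities on the range fibres. Exhausting $\mathcal G$ by compact sets gives a sequence of such densities that is asymptotically invariant in measure. This is amenability of $(\mathcal G,\lambda,\mu)$ [ADR, Proposition 3.2.14]. ∎

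### 4.2. A space of kernels

The (WCP) gives information only about continuous functions on $\mathcal G$, whereas Lemma 4.1 involves Borel functions. We pass from one to the other by means of a single $\mathcal G$-space.

Let $Y$ be the set of pairs $(x,m)$, where $x\in\mathcal G^{(0)}$ and $m$ is a linear functional on $C_c(\mathcal G\times\mathcal G)$ satisfying
$$|m(h)|\le\iint|h|\,d\lambda^x\,d\lambda^x\qquad\text{for all } h .$$
Thus $m$ is a measure on $\mathcal G^x\times\mathcal G^x$. Give $Y$ the topology of convergence of $x$ and of all the numbers $m(h)$.

The right-hand side above is continuous in $x$, so Tychonoff's theorem shows that $(x,m)\mapsto x$ is proper. The space $Y$ is therefore locally compact and Hausdorff. It is second countable, since countably many functions $h$ define its topology.

The groupoid acts on $Y$ by simultaneous left translation of the two variables. To check continuity, let $\gamma$ range over a compact set. Extend $(\gamma,\gamma_1,\gamma_2)\mapsto h(\gamma\gamma_1,\gamma\gamma_2)$ from its closed domain to a compactly supported continuous function of the three variables. Its integral against $m$ is jointly continuous in $\gamma$ and $m$, because the masses of the measures $|m|$ on a fixed compact set are uniformly bounded.

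For $b\in\mathscr B$ with $|b|\le1$, define
$$\sigma_b(x)=\big(x,\ b(\gamma_1^{-1}\gamma_2)\,d\lambda^x(\gamma_1)\,d\lambda^x(\gamma_2)\big).$$
This is an equivariant Borel section of $Y$, and it is continuous if $b$ is. It induces a $*$-homomorphism $\sigma_b^*:C_c(Y\rtimes\mathcal G)\to\mathscr B$ with
$$(\sigma_b^*F)(\gamma)=F(\sigma_b(r(\gamma)),\gamma),\qquad \Lambda_x(\sigma_b^*F)=\Lambda_{\sigma_b(x)}(F). \tag{4.1}$$

**Proposition 4.2.** *Suppose that $Y\rtimes\mathcal G$ is inner exact and that $\pi_0$ factors through $C_r^*(\mathcal G)$. Then $(\mathcal G,\lambda,\mu)$ is amenable.*

*Proof.* Fix $b\in\mathscr B$ with $|b|\le1$. We verify the inequality of Lemma 4.1 in three steps.

*Step 1: $\pi_0\circ\sigma_b^*$ extends to $C_r^*(Y\rtimes\mathcal G)$.* Choose $b_n\in C_c(\mathcal G)$ with $|b_n|\le1$ and $b_n\to b$ $\nu$-almost everywhere.

By quasi-invariance, for almost every $x$ we have $b_n(\gamma_1^{-1}\gamma_2)\to b(\gamma_1^{-1}\gamma_2)$ for $\lambda^x\otimes\lambda^x$-almost every pair. Hence $\sigma_{b_n}(x)\to\sigma_b(x)$ almost everywhere.

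Let $F\in C_c(Y\rtimes\mathcal G)$. The functions $\sigma_{b_n}^*F$ converge almost everywhere to $\sigma_b^*F$. They are uniformly bounded and supported in a fixed compact set, so $\pi_0(\sigma_{b_n}^*F)\to\pi_0(\sigma_b^*F)$ weakly. They are also continuous, so the hypothesis and (4.1) give
$$\|\pi_0(\sigma_{b_n}^*F)\|\le\|\sigma_{b_n}^*F\|_r\le\|F\|_r .$$
The same bound therefore holds for $\pi_0(\sigma_b^*F)$.

*Step 2: $\|\pi_0(\sigma_b^*F)\|\le\|\pi_1(\sigma_b^*F)\|$.* Let $Z\subset Y$ be the support of $(\sigma_b)_*\mu$.

For almost every $x$, quasi-invariance gives $\gamma^{-1}\sigma_b(x)=\sigma_b(s(\gamma))\in Z$ for $\lambda^x$-almost every $\gamma$. Since $Z$ is closed and $\lambda^x$ has full support, this holds for every $\gamma\in\mathcal G^x$. Thus $Z$ is the closure of a union of orbits, and so it is invariant.

The representation of Step 1 vanishes on $C_c((Y\setminus Z)\rtimes\mathcal G)$. By inner exactness, it factors through $C_r^*(Z\rtimes\mathcal G)$. As $z\mapsto\|\Lambda_z(F)\|$ is lower semicontinuous,
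$$\|\pi_0(\sigma_b^*F)\|\le\sup_{z\in Z}\|\Lambda_z(F)\|=\operatorname*{ess\,sup}_{x}\|\Lambda_{\sigma_b(x)}(F)\|=\|\pi_1(\sigma_b^*F)\|.$$

*Step 3.* Given $f,g\in C_c(\mathcal G)$, choose $\chi\in C_c(\mathcal G)$ equal to $1$ on the support of $f*b*g$, and put
$$F((x,m),\gamma)=\chi(\gamma)\iint f(\gamma_1)\,g(\gamma_2^{-1}\gamma)\,dm(\gamma_1,\gamma_2).$$
This function is continuous, by the extension argument used above for the action. It has compact support because the moment map is proper. Since $\sigma_b^*F=f*b*g$, Step 2 gives
$$\|\pi_0(f)\pi_0(b)\pi_0(g)\|\le\|f\|_{C^*(\mathcal G)}\,\|\pi_1(b)\|\,\|g\|_{C^*(\mathcal G)} .$$
Letting $f$ and $g$ run through an approximate unit of norm at most $1$ gives $\|\pi_0(b)\|\le\|\pi_1(b)\|$. ∎

### 4.3. Proof of the equivalences in Theorem C

Amenability passes to semi-direct products, and it implies both the (WCP) and strong amenability at infinity. Amenability at infinity implies KW-exactness [AD, §9.1]. This gives (1) ⇒ (2) ⇒ (3) ⇒ (4) and (1) ⇒ (5).

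Either (4) or (5) implies that $\mathcal G$ has the (WCP) and that $Y\rtimes\mathcal G$ is inner exact, for the space $Y$ of §4.2. Under (4), apply KW-exactness to
$$0\to C_0(Y\setminus Z)\to C_0(Y)\to C_0(Z)\to0$$
for each closed invariant set $Z$. Under (5), the groupoids $\mathcal G$, $Y\rtimes\mathcal G$ and $Z\rtimes\mathcal G$ all have the (WCP). Exactness of the reduced sequence then follows from that of the full sequence.

By Proposition 4.2, $(\mathcal G,\lambda,\mu)$ is amenable for every quasi-invariant measure $\mu$. Kranz's theorem [Kr2, Theorem A] states that a $\sigma$-compact locally compact groupoid with Hausdorff unit space and a Haar system is topologically amenable if and only if it is measurewise amenable. Hence (1) holds. ∎

### 4.4. A type I example

We prove the last assertion of Theorem C by adapting the constructions of [HLS, Wi, AF] to a connected group.

Let $\Gamma$ be a cocompact surface group in $H=PSL_2(\mathbb R)$, and let $\Gamma_n$ be the intersection of its subgroups of index at most $n$. Put $M_n=H/\Gamma_n$. Let $M$ be the one-point compactification of $\bigsqcup M_n$, with $H$ fixing $\infty$.

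The groups $\Gamma_n$ are normal in $\Gamma$ and have trivial intersection. By cocompactness, a given compact subset of $H$ contains no non-trivial element fixing a point of $M_n$, once $n$ is large. It follows that
$$\mathcal I=\{(x,h):x\ne\infty,\ hx=x\}\cup\{(\infty,e)\}$$
is a closed normal étale subgroupoid of $M\rtimes H$.

The quotient $\mathcal G=(M\rtimes H)/\mathcal I$ is therefore locally compact and Hausdorff, and the quotient map is a local homeomorphism. Since $H$ is unimodular, its Haar measure induces a Haar system on $\mathcal G$. Over $M_n$ this groupoid is $M_n\times M_n$. Its isotropy group at $\infty$ is $H$, so it is not amenable. The exact sequence
$$0\to\bigoplus_n\mathcal K(L^2(M_n))\to C^*(\mathcal G)\to C^*(H)\to0$$
shows that $C^*(\mathcal G)$ is of type I.

By [LS], every unitary representation of $\Gamma$ is weakly contained in $\bigoplus_n\ell^2(\Gamma/\Gamma_n)$. Every unitary representation $\pi$ of $H$ is contained in
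$$\pi\otimes L^2(H/\Gamma)=\operatorname{Ind}_\Gamma^H(\pi|_\Gamma).$$
It is therefore weakly contained in the sum of the increasing sequence of representations $L^2(M_n)$.

Choose $x_n\in M_n$, and write $a_\infty$ for the image of $a\in C^*(\mathcal G)$ in $C^*(H)$. If $a\in C_c(\mathcal G)$, uniform continuity shows that $\Lambda_{x_n}(a)$ differs by $o(1)$ in norm from the action of $a_\infty$ on $L^2(M_n)$. Hence
$$\lim_n\|\Lambda_{x_n}(a)\|=\|a_\infty\|_{C^*(H)},$$
and by density this holds for all $a\in C^*(\mathcal G)$.

An element killed by all regular representations thus lies in $\bigoplus_n\mathcal K(L^2(M_n))$, on which the $\Lambda_{x_n}$ are jointly faithful. So $\mathcal G$ has the (WCP). ∎

## 5. Open questions and comments

Theorem A concerns graphs and groupoids. We do not know an exact group without FDC, and in particular we do not settle the question of [GTY2] about amenable groups. By Theorem B, an exact group of type $FP_\infty$ with free abelian subgroups of unbounded rank would be an example.

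We also do not decide whether Thompson's group $F$ is exact. Theorem B shows that its exactness cannot be established through FDC, sFDC or asymptotic property C.

## References

[AD] C. Anantharaman-Delaroche, *Groupoid exactness and the weak containment problem*, arXiv:1605.05117.

[AD03] C. Anantharaman-Delaroche, *On spectral characterizations of amenability*, Israel J. Math. 137 (2003).

[ADR] C. Anantharaman-Delaroche and J. Renault, *Amenable groupoids*, Monogr. Enseign. Math. 36, 2000.

[AF] V. Alekseev and M. Finn-Sell, *Non-amenable principal groupoids with weak containment*, Int. Math. Res. Not. (2018).

[BEW] A. Buss, S. Echterhoff and R. Willett, *Amenability and weak containment for actions of locally compact groups on $C^*$-algebras*, Mem. Amer. Math. Soc. 301 (2024).

[BG] K. Brown and R. Geoghegan, *An infinite-dimensional torsion-free $FP_\infty$ group*, Invent. Math. 77 (1984).

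[DZ] A. Dranishnikov and M. Zarichnyi, *Asymptotic dimension, decomposition complexity, and Haver's property C*, Topology Appl. 169 (2014).

[FLZ] B. Fu, K. Li and J. Zhang, *Quasi-locality and weak containment for Roe algebras*, arXiv:2611.21255.

[GTY1] E. Guentner, R. Tessera and G. Yu, *A notion of geometric complexity and its application to topological rigidity*, Invent. Math. 189 (2012).

[GTY2] E. Guentner, R. Tessera and G. Yu, *Discrete groups with finite decomposition complexity*, Groups Geom. Dyn. 7 (2013).

[GWY] E. Guentner, R. Willett and G. Yu, *Dynamical complexity and controlled operator K-theory*, Astérisque 451 (2024).

[HLS] N. Higson, V. Lafforgue and G. Skandalis, *Counterexamples to the Baum–Connes conjecture*, Geom. Funct. Anal. 12 (2002).

[HR] N. Higson and J. Roe, *Amenable group actions and the Novikov conjecture*, J. Reine Angew. Math. 519 (2000).

[Kr1] J. Kranz, *The weak containment problem for étale groupoids which are strongly amenable at infinity*, arXiv:2011.13852.

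[Kr2] J. Kranz, *Topological and measurewise amenability for locally compact groupoids*, arXiv:2611.10010.

[Kro] P. Kropholler, *On groups of type $(FP)_\infty$*, J. Pure Appl. Algebra 90 (1993).

[LS] A. Lubotzky and Y. Shalom, *Finite representations in the unitary dual and Ramanujan groups*, Contemp. Math. 347 (2004).

[Ma] M. Matsumura, *A characterization of amenability of group actions on $C^*$-algebras*, J. Operator Theory 72 (2014).

[Oz] N. Ozawa, *Amenable actions and exactness for discrete groups*, C. R. Acad. Sci. Paris 330 (2000).

[Pa] P. Papasoglu, *Polynomial growth and asymptotic dimension*, Israel J. Math. 255 (2023).

[Re] J. Renault, *A groupoid approach to $C^*$-algebras*, Lecture Notes in Math. 793, 1980.

[RTY] D. Ramras, R. Tessera and G. Yu, *Finite decomposition complexity and the integral Novikov conjecture for higher algebraic K-theory*, J. Reine Angew. Math. 694 (2014).

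[STY] G. Skandalis, J.-L. Tu and G. Yu, *The coarse Baum–Connes conjecture and groupoids*, Topology 41 (2002).

[Tu] J.-L. Tu, *Remarks on Yu's "property A" for discrete metric spaces and groups*, Bull. Soc. Math. France 129 (2001).

[Wi] R. Willett, *A non-amenable groupoid whose maximal and reduced $C^*$-algebras are the same*, Münster J. Math. 8 (2015).
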